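# Stability of damped contraction and applications to diffusion in quantum circuits

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a conserved charge diffuses in a class of closed, deterministic, translation-invariant quantum lattice systems: brickwork Floquet circuits on $\mathbb Z^d$, $d\ge2$. The result holds at every density, for an open set of charge-conserving gates whose Haar measure tends to one as the on-site dimension grows. For each such gate the Green–Kubo diffusion matrix exists and is positive definite, and the charge correlation function converges to the heat kernel under diffusive scaling. The main abstract result is that a one-step contraction for an artificially damped circuit survives extensive perturbations. We apply it scale by scale to remove the damping.

## 1. Introduction

Place a copy of $\mathbb C^2\otimes\mathbb C^q$ at each site $x\in\mathbb Z^d$. The first factor carries an occupation number $n_x\in\{0,1\}$, and the second is a neutral spin. Fix a unitary *gate* $U$ on the $m=2^d$ sites of a cube, commuting with the number of particles in the cube. Layer $t$ of the circuit applies $U$ to every *block*
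$$b=x+\{0,1\}^d,\qquad x\in2\mathbb Z^d+t\mathbf 1,\qquad\mathbf 1=(1,\dots,1).$$
If $\mathcal U_t$ denotes the action of layer $t$ on observables, the time evolution is
$$\alpha_t=\mathcal U_{t-1}\cdots\mathcal U_1\mathcal U_0.\tag{1.1}$$

For $\rho\in(0,1)$, let $\langle\cdot\rangle_\rho$ be the invariant product state in which each site is occupied with probability $\rho$ and each spin is maximally mixed. With $\hat n_x=(n_x-\rho)/\sqrt{\rho(1-\rho)}$, the charge correlation function and its Fourier transform are
$$S(y,t)=\frac1m\sum_{x\in\{0,1\}^d}\big\langle\hat n_{x+y}\,\alpha_t(\hat n_x)\big\rangle_\rho,\qquad\widehat S(k,t)=\sum_ye^{-ik\cdot y}S(y,t).$$

Transport is called *normal* if there is a positive definite matrix $D$ such that, for all $p\in\mathbb R^d$,
$$\lim_{z\uparrow1}\frac{(1-z)^2}2\sum_{t\ge0}z^t\sum_y(p\cdot y)^2S(y,t)=p\cdot Dp,\tag{1.2}$$
and, locally uniformly in $t\ge0$,
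$$\lim_{\delta\to0}\widehat S\big(\delta p,\lfloor t/\delta^2\rfloor\big)=e^{-t\,p\cdot Dp}.\tag{1.3}$$
The first limit is the Abel-summed Green–Kubo formula, written as a mean square displacement. The second says that in linear response the density obeys the heat equation.

Deriving such laws from reversible many-body dynamics is a long-standing problem [BLR00, B+21]. To our knowledge, (1.2) and (1.3) have not been proved for any open set of closed quantum lattice systems with local interactions. We prove them for an open set of gates, in every dimension $d\ge2$.

### 1.1. Illustration of the main results

Call an observable *classical* if it is a function of the occupation numbers. If non-classical observables never became classical again, the charge would follow an exclusion process. The difficulty is to bound this backflow uniformly in time and volume. We do so with two abstract theorems, the second of which requires a condition on the single gate $U$ (Assumption 3.1).

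- Theorem 3.2 shows that the contraction property of a damped circuit is stable under perturbations that are small per gate compared with the damping.
- Theorem 3.3 uses this stability repeatedly to send the damping to zero. It concludes that the total backflow of the unitary circuit is small.

These have two applications.

**1.1.1. Normal diffusion.** In Section 5 we show that every gate satisfying Assumption 3.1 with $\varepsilon\le\varepsilon_0(d)$ obeys (1.2) and (1.3) at every density, with $D=\frac12I+O(\varepsilon)$. See Theorem 5.1.

**1.1.2. Typical gates.** In Section 6 we show that these gates include an open set whose Haar measure tends to one as $q\to\infty$. See Theorem 6.1. The gate is chosen once and then repeated in space and time, and $q$ stays fixed in the limits (1.2) and (1.3).

### 1.2. Background

**1.2.1. Classical systems and particles in a medium.** Diffusion has been derived for the periodic Lorentz gas [BS81]. It is also known for lattice models in which chaotic maps at each site supply the randomness [BK13, CLO23], and for certain solvable cellular automata [MKP17]. For a single quantum particle, it is known in a random potential in a weak coupling limit [ESY08], and for all times in contact with ideal reservoirs in dimensions $d\ge4$ [DF11] and $d\ge3$ [DK13].

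**1.2.2. Quantum circuits.** If the gates are resampled independently at each time, the averaged charge follows a random walk [KVH18, RPK18]. Our on-site space is the one used in [KVH18]. For time-periodic circuits, diffusive behaviour was obtained in [FCDC19] after averaging over disorder and taking $q\to\infty$. For a fixed dynamics, lower bounds on $D$ can be derived from special conserved quantities [Pro14].

Exact results on relaxation are available for fine-tuned circuits, such as dual-unitary and Clifford ones [KBP21, KR26]. Stability under perturbation has been studied in dilute or noisy settings [KBP21], or under further hypotheses [RKPB24]. Damping large observables is the basis of a numerical method [RKP22], whose accuracy rests on heuristic estimates of backflow [KPR22].

**1.2.3. Relationship with other works and future directions.** One motivation for this work is an idea of Agresti, Cooperman and Flynn [ACF26] on the mixing of passive scalars. They work with a one-step contraction, with no loss of derivatives, in a norm that discounts high frequencies. A $C^1$-small diffeomorphism is far from the identity as an operator, yet it multiplies that norm by a factor close to one. The margin in the contraction therefore absorbs it, and the perturbed estimate can be iterated.

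Theorem 3.2 resembles this scheme. The number of gates that act nontrivially on an observable is analogous to the frequency, and an exponential weight in that number to the negative Sobolev weight. Our perturbations are extensive, and they too are absorbed by the margin. Unlike in [ACF26], the weight is not contracted by the true dynamics, so it must be introduced artificially and then removed.

Several other ingredients are borrowed.

- The first-return operator is a discrete Mori memory kernel [Mor65].
- Lemma 4.1 is Toom's argument [Too80], in the form with cycles from [SST22], run in a spatial direction.
- The multiscale sets of Lemma 4.2 are in the spirit of [Gác01]. Inclusion–exclusion over coherent faults goes back to [AGP06]; see also [TK26].
- The tree bound (4.4) is that of Kotecký and Preiss [KP86].
- Section 5 combines a sector condition, as in [Var95], with two-scale convergence [All92].
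- Assumption 3.1 is a variant of quantum expansion [Has07].

Our results do not cover $d=1$, small $q$, time-independent Hamiltonians, or hydrodynamics beyond linear response. The hypothesis $d\ge2$ is used only in Lemma 4.1.

**Notation.** Constants $C,c>0$ depend only on $d$ and may change from line to line. Balls $B(g,r)$ are closed and taken in the sup norm.

## 2. Preliminaries

### 2.1. Observables and layers

Let $\mathcal H$ be the completion of the local observables for the inner product $\langle A,B\rangle=\langle A^*B\rangle_\rho$. It is a tensor product over sites. The gate on a block $b$ acts on it unitarily by $\mathcal U_bA=U^*AU$.

Let $N_b=\sum_{x\in b}n_x$. We use two orthogonal projections:

- $E_x$ acts on the factor at $x$ and projects onto functions of $n_x$;
- $P_b$ acts on the factors in $b$ and projects onto functions of $N_b$.

Each has the form $A\mapsto\sum_j\pi^j\operatorname{tr}(\pi^jA)/\operatorname{tr}\pi^j$, where the $\pi^j$ are the spectral projections of $n_x$ or $N_b$ and the trace is over the sites concerned. In particular, neither depends on $\rho$. They satisfy
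$$\mathcal U_bP_b=P_b\mathcal U_b=P_b,\qquad E_xP_b=P_bE_x=P_b\quad(x\in b).\tag{2.1}$$

Let $P=\prod_xE_x$ be the projection onto classical observables, and put $Q=1-P$. Let $\Pi_t$ be the product of the $P_b$ over layer $t$, so that $Q\Pi_t=\Pi_tQ=0$.

To make the evolution autonomous, we record the parity of the next layer. On $\mathcal H\oplus\mathcal H$, let $J$ exchange the components, and put
$$\mathbb U=J\operatorname{diag}(\mathcal U_0,\mathcal U_1),\qquad\Pi=\operatorname{diag}(\Pi_0,\Pi_1).$$
The projections $P$ and $Q$ act on both components.

We label the gate on $x+\{0,1\}^d$ in layer $t$ by $g=(x,t)$, and write $\mathcal U_g$ and $P_g$ accordingly. These labels form a subgroup $\Gamma$ of $\mathbb Z^{d+1}$.

### 2.2. Fourier decomposition

Choose a one-site orthonormal basis containing $1$ and $\hat n$. Tensor products give an orthonormal basis $(\phi_a)$ of $\mathcal H\ominus\mathbb C1$. Let $\bar a$ be the barycenter of the support of $\phi_a$.

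Call a bounded operator $T$ on this space *local* if it commutes with translations by $2\mathbb Z^d$, and if $T\phi_a$ and $T^*\phi_a$ are finite combinations of basis vectors. Its fiber at $k\in\mathbb R^d$ is
$$(T(k)u)(a')=\sum_a\langle\phi_{a'},T\phi_a\rangle\,e^{ik\cdot(\bar a-\bar a')}u(a).$$
It acts on periodic functions $u$ that are square summable modulo translations.

The map $T\mapsto T(k)$ preserves products and adjoints. The bound $\|T(k)\|\le\|T\|$ holds for almost every $k$ by Plancherel's theorem, and then for every $k$ by continuity of the matrix entries. Both $T(k)$ and $T(k)^*$ are strongly continuous in $k$.

The same applies on $\mathcal H\oplus\mathcal H$. Let $e$ be the unit vector that equals $(2m)^{-1/2}$ on every basis element $\hat n_x$, in both components, and vanishes elsewhere. Translation by $\mathbf 1$ exchanges the two layers, so
$$\widehat S(k,t)=\langle e,\mathbb U(k)^te\rangle.\tag{2.2}$$

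## 3. Setup and abstract results

### 3.1. Scrambling gates and the first-return operator

**Assumption 3.1** (Scrambling). The gate $U$ is *$\varepsilon$-scrambling* if, for every site $x$ of its block $b$,
$$\|E_x\,\mathcal U_b(1-P_b)\,E_x\|\le\varepsilon.$$

In words: apart from functions of the conserved charge, almost nothing that is classical at a site before the gate is still classical there afterwards.

The norm does not depend on $\rho$. Indeed, right multiplication by a suitable positive function of $N_b$ is an isometry between the inner products at two densities, and it commutes with $E_x$, $P_b$ and $\mathcal U_b$.

Define the *first-return operator* on the range of $P$ by
$$F(z)=\sum_{t\ge1}z^tF_t,\qquad F_t=P\mathbb U(Q\mathbb U)^{t-1}P,\qquad|z|<1.\tag{3.1}$$
The Schur complement formula gives
$$P(1-z\mathbb U)^{-1}P=(1-F(z))^{-1}.\tag{3.2}$$

The *backflow* is $K(z)=F(z)-zJ\Pi$. By (2.1) and $Q\Pi=0$,
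$$JK(z)=(1-\Pi)\,JK(z)\,(1-\Pi).\tag{3.3}$$

### 3.2. Statement of the abstract results

The *damped circuit* with parameter $w\in\mathbb C$ has gates $P_g+w\,\mathcal U_g(1-P_g)$. We allow the following perturbations of it. An *insertion* $\gamma$ consists of

- a finite nonempty set $\Lambda_\gamma\subset\Gamma$;
- a coefficient $c_\gamma\in\mathbb C$;
- for each $g\in\Lambda_\gamma$, a contraction $X_{\gamma,g}$ acting on the block of $g$, with $X_{\gamma,g}=(1-P_g)X_{\gamma,g}(1-P_g)$.

Let $\mathcal I$ be a countable $\Gamma$-invariant family of insertions. Define $F_t^{w,\mathcal I}$ as a sum over finite collections of insertions whose sets $\Lambda_\gamma$ are disjoint and lie in the $t$ layers of (3.1). The term of a collection is $\prod c_\gamma$ times the product (3.1), in which each $g\in\Lambda_\gamma$ is replaced by $X_{\gamma,g}$ and all other gates are damped.

**Theorem 3.2** (Stability of damped contraction). *Suppose that*
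$$|w|+2\sum_{\gamma\in\mathcal I/\Gamma}|c_\gamma|\le1,\tag{3.4}$$
*where the sum is over translation classes. Then $\big\|\sum_{t\ge1}z^tF_t^{w,\mathcal I}\big\|\le1$ for all $|z|<1$.*

The theorem makes no assumption on the gate. The margin $1-|w|$ is a margin per gate, so it can pay for any number of simultaneous insertions.

**Theorem 3.3** (From damped to unitary dynamics). *Let $d\ge2$. There is $\varepsilon_1=\varepsilon_1(d)>0$ such that, if $U$ is $\varepsilon$-scrambling with $0<\varepsilon\le\varepsilon_1$, then*
$$\sup_{|z|<1}\|K(z)\|\le C\varepsilon.$$
*Moreover, $K$ is a uniform limit, on the unit disc, of polynomials in $z$ with local coefficients.*

**Remark 3.4.** By Section 2.2, the fibers $K(z,k)$ then extend to $|z|\le1$ and obey the same bound. They and their adjoints are strongly continuous in $(z,k)$.

## 4. Proof of Theorems 3.2 and 3.3

### 4.1. Proof of Theorem 3.2

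We write the perturbed circuit as the iteration of a single contraction on a larger space.

Order the gates by time, and lexicographically within each layer. At a given stage, call an insertion *open* if its first gate has been applied and its last gate has not. The larger space is $\bigoplus_{\mathcal O}\mathcal H$, with one sector for each finite set $\mathcal O$ of open insertions.

**Step 1** (one gate). The gate $g$ will preserve the ranges of $P_g$ and of $1-P_g$. On the range of $P_g$, it is the identity in the sectors where no open insertion contains $g$, and zero in the others. On the range of $1-P_g$ there are three cases.

(a) If two or more open insertions contain $g$, it is zero.

(b) If exactly one open insertion $\gamma$ contains $g$, and $g$ is not its last gate, it applies $X_{\gamma,g}$ and keeps the sector.

(c) Group the remaining sectors according to the set $\mathcal O_0$ of open insertions that do not contain $g$. Within a group the transitions are

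- $\mathcal O_0\to\mathcal O_0$, by $w\,\mathcal U_g+\sum_{\Lambda_\gamma=\{g\}}c_\gamma X_{\gamma,g}$;
- $\mathcal O_0\to\mathcal O_0\cup\{\gamma\}$, by $\sqrt{c_\gamma}\,X_{\gamma,g}$, if $|\Lambda_\gamma|\ge2$ and $g$ is the first gate of $\gamma$;
- $\mathcal O_0\cup\{\gamma\}\to\mathcal O_0$, by $\sqrt{c_\gamma}\,X_{\gamma,g}$, if $g$ is the last gate of $\gamma$.

Different groups have disjoint sets of output sectors, and these are distinct from the sectors in (b).

Let $s_1$ and $s_2$ be the sums of $|c_\gamma|$ over classes with $|\Lambda_\gamma|=1$ and $|\Lambda_\gamma|\ge2$ respectively. Each class has exactly one member whose first gate is $g$, and exactly one whose last gate is $g$. The squared norm of a block matrix is at most the sum of the squared norms of its entries. For one group this sum is at most
$$(|w|+s_1)^2+2s_2\le|w|+s_1+2s_2\le1.$$
So every gate is a contraction.

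**Step 2** (iteration). If a block misses the support of a local vector, its gate only deletes the sectors in which an open insertion contains it. The product over a layer is therefore defined on local vectors and extends to a contraction. Identifying sectors that differ by a time translation of two layers, we obtain one contraction $\mathbb V$ on the enlarged version of $\mathcal H\oplus\mathcal H$.

Let $\widehat P$ project onto the classical vectors in the sector $\mathcal O=\emptyset$. Let $\widehat Q$ act as $Q$ in every sector. Then $\widehat P\widehat Q=0$, and by construction
$$F_t^{w,\mathcal I}=\widehat P\,\mathbb V(\widehat Q\mathbb V)^{t-1}\widehat P.$$

Take $u=\widehat Pu$, and put $v=\sum_{t\ge1}(z\widehat Q\mathbb V)^tu$. Then
$$z\widehat P\mathbb V(u+v)=\sum_tz^tF_t^{w,\mathcal I}u,\qquad z\widehat Q\mathbb V(u+v)=v.$$
Consequently
$$\Big\|\sum_tz^tF_t^{w,\mathcal I}u\Big\|^2+\|v\|^2\le\|u+v\|^2=\|u\|^2+\|v\|^2.\qquad\square$$

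### 4.2. Histories

For $T\subset b$, put $e^T=\prod_{x\in T}(1-E_x)\prod_{x\in b\setminus T}E_x$. Split each gate as $\mathcal U_g=P_g+\mathcal U_g^{\rm st}+\mathcal U_g^{\rm sp}$, where
$$\mathcal U_g^{\rm st}=\sum_{T\cup T'\ne b}e^{T'}\mathcal U_g(1-P_g)e^T,\qquad\mathcal U_g^{\rm sp}=\sum_{T\cup T'=b}e^{T'}\mathcal U_g(1-P_g)e^T.$$
Both operators are unchanged by multiplication with $1-P_g$ on either side. By Assumption 3.1 and by the definitions,
$$\|\mathcal U_g^{\rm st}\|\le\sigma:=4^m\varepsilon,\qquad E_x\,\mathcal U_g^{\rm sp}E_x=0\quad(x\in b).\tag{4.1}$$

A *history* $h$ consists of a starting parity, a length $t(h)$, and a choice of one of the three terms for each gate in those layers. We call the gate *inactive*, *stuck* or *spreading* accordingly. The last two kinds are *active*, and we require that only finitely many gates be active.

Let $T_h$ be the product (3.1) with these choices. Then $F(z)=\sum_hz^{t(h)}T_h$. For a local input and a fixed length, only finitely many histories contribute, because gates outside the light cone of the input must be inactive. All rearrangements below are understood in this sense.

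**Lemma 4.1** (Toom cycle). *Suppose that $T_h\ne0$ and that $g$ is active. Then, for some $n\ge1$, there is a set of at most $4n$ gates that contains $g$, contains $n$ stuck gates, and is connected under steps of sup norm one.*

*Proof.* Let $v$ be a spreading gate and $x$ a site of its block. We claim that the gate containing $x$ in the previous layer, or the one in the next layer, is active. Otherwise (2.1), or the factor $P$ at the ends of (3.1), supplies a factor $E_x$ on each side of $\mathcal U_v^{\rm sp}$. Then $T_h=0$ by (4.1).

Apply the claim to the corners $(1,1,1,\dots,1)$ and $(1,0,1,\dots,1)$ of the block. We obtain active gates $v^\pm$ at distance one from $v$, whose spatial coordinates satisfy
$$x_1(v^\pm)=x_1(v)+1,\qquad x_2(v^\pm)=x_2(v)\pm1.$$

We build a walk from $g$ to $g$ with some marked positions, using three moves:

- a *climb* $v\to v^+$;
- a *descent* $v^-\to v$;
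- a *switch* $v^+\to v^-$, made through $v$.

Start with the trivial walk and one mark at $g$. If some mark sits at a spreading gate, choose such a gate $v$ with $x_1$ minimal. At that mark insert the loop $v\to v^+\to v^-\to v$, and replace the mark by marks at $v^+$ and $v^-$. Whenever two marks sit at the same gate, erase the part of the walk between them and merge them. Repeat.

Marks and switches alternate along the walk, beginning and ending with a mark. Each round removes a spreading mark at the lowest level of $x_1$ and creates marks only at the next level. There are finitely many active gates, so the process stops. It ends with $n\ge1$ marks at distinct stuck gates, and $n-1$ switches.

A switch changes $x_2$ by $-2$, and each other move changes it by $+1$. The walk is closed, so there are $2(n-1)$ other moves. It therefore has $4(n-1)$ unit steps. $\square$

Set $L=20$. Call a finite nonempty set $Y\subset\Gamma$ *thick at $g$* if, for every $y\in Y$ and $i\ge0$, the ball $B(y,L4^i)$ contains either $g$ or at least $2^i$ points of $Y$. A union of sets thick at $g$ is thick at $g$. Let $\chi_Y(h)$ be the indicator that all gates of $Y$ are stuck.

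**Lemma 4.2** (Local certificates). *There are translation-covariant numbers $\mu_g(Y)$, with $\mu_g(\emptyset)=0$, such that*
$$\sum_{|Y|=u}|\mu_g(Y)|\le C^u,\qquad\text{and}\qquad\sum_Y\mu_g(Y)\chi_Y(h)=1\tag{4.2}$$
*whenever $T_h\ne0$ and $g$ is active in $h$.*

*Proof.* **Step 1** (a thick set of stuck gates exists). Take the connected set of Lemma 4.1 and $n$ of its stuck gates. As long as a remaining point $y$ and an index $i$ violate thickness, delete the fewer than $2^i$ remaining points in $B(y,L4^i)$.

The centers used at level $i$ are more than $L4^i$ apart, so the balls of radius $L4^i/2$ around them are disjoint. Each such ball contains at least $L4^i/2$ points of the connected set, since that set also contains $g$, which lies outside the ball. Thus there are at most $8n/(L4^i)$ centers at level $i$. The number of deleted points is at most
$$\sum_{i\ge0}2^i\,\frac{8n}{L4^i}=\frac{16n}L<n.$$
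The points that remain form a thick set.

**Step 2** (counting). Let $Y=Y_0$ be thick at $g$, with $u$ points. For $i\ge1$, choose a maximal subset $Y_i\subset Y_{i-1}$ whose points are more than $2L4^i$ from each other and from $g$. Thickness gives $|Y_i|\le u2^{-i}$, so $Y_i$ is eventually empty.

Put $a_i=u2^{1-i}$, and suppose $a_i\ge1$. The set $Y_{i-1}$ has at most $a_i$ points and lies within distance $2L4^i$ of $Y_i\cup\{g\}$. That neighborhood has at most $2a_i(5L4^i)^{d+1}$ points. Given $Y_i$, there are therefore at most $\big(2\mathrm e\,(5L4^i)^{d+1}\big)^{a_i}$ choices for $Y_{i-1}$. The product over $i$ is at most $C^u$.

**Step 3** (inclusion–exclusion). Let $f(Y)$ be the indicator that $Y$ contains a set thick at $g$, and put
$$\mu_g(Y)=\sum_{Y'\subset Y}(-1)^{|Y\setminus Y'|}f(Y').$$
Möbius inversion and Step 1 give the identity in (4.2).

If $Y$ is nonempty and not thick, some point of $Y$ lies in no thick subset of $Y$. Adding or removing that point does not change $f$ on subsets of $Y$, so $\mu_g(Y)=0$. For thick $Y$ we have $|\mu_g(Y)|\le2^{|Y|}$, and Step 2 gives the bound in (4.2). $\square$

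### 4.3. Proof of Theorem 3.3

By (4.2), we may fix $C_1\ge2$ such that, for all $u\ge1$,
$$(u+1)(2\mathrm e)^{u+1}\sum_{|Y|=u}|\mu_g(Y)|\le C_1^u.\tag{4.3}$$
Put $R=2C_1$ and $\kappa_n=R^{-n}$. Choose $\varepsilon_1$ so that $C_1\sigma\le1/16$.

**Step 1** (approximations). For $n\ge0$ define
$$f_g^{\ge n}=\sum_{|Y|\ge n}\mu_g(Y)\chi_Y,\qquad w_g^n=1-\kappa_nf_g^{\ge n},$$
and
$$M_n(z)=\sum_hz^{t(h)}\,T_h\prod_{g\text{ active}}w_g^n(h).$$
By (4.2), $w_g^0=0$ on all histories that contribute, so $M_0(z)=zJ\Pi$. For a fixed length and a fixed local input, $f_g^{\ge n}=0$ once $n$ is large. The corresponding Taylor coefficient of $M_n$ then agrees with $F_t$ on that input.

To compare $M_n$ with $M_{n+1}$, take $\tau\in[0,1]$ and put
$$w_g=(1-\tau)w_g^n+\tau w_g^{n+1},\qquad\kappa=(1-\tau)\kappa_n+\tau\kappa_{n+1}.$$
Using (4.2), on contributing histories we can write
$$w_g=1-\kappa+\sum_{1\le|Y|\le n}\beta_g(Y)\chi_Y,\qquad|\beta_g(Y)|\le\kappa\,|\mu_g(Y)|,$$
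$$\partial_\tau w_g=\sum_{|Y|\ge n\vee1}\beta'_g(Y)\chi_Y,\qquad|\beta'_g(Y)|\le R\kappa\,|\mu_g(Y)|.$$
Thus $w_g$ is a damping $1-\kappa$, corrected by terms that involve only small certificates. Its derivative involves only large ones.

**Step 2** (expansion in insertions). For complex $\xi$ and $\eta$, consider
$$\sum_hz^{t(h)}\,T_h\prod_{g\text{ active}}\xi\,(w_g+\eta\,\partial_\tau w_g).$$
Expand the product. Each active gate $g$ contributes $\xi$ times one of the following:

- the factor $1-\kappa$;
- a *small tag* $(g,Y)$, with coefficient $\beta_g(Y)$ and factor $\chi_Y$;
- a *large tag* $(g,Y)$, with coefficient $\eta\beta'_g(Y)$ and factor $\chi_Y$.

A tag has *root* $g$ and *support* $\{g\}\cup Y$.

For a fixed collection of tags with distinct roots, the sum over histories factorizes over gates:

- a gate outside all supports is damped, with $w=\xi(1-\kappa)$;
- a gate in one of the sets $Y$ becomes $\xi\,\mathcal U_g^{\rm st}$, times $1-\kappa$ if it is not a root;
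- any other root becomes $\xi\,\mathcal U_g(1-P_g)$.

Group the tags into components connected by overlapping supports. Each component is an insertion $\gamma$, with $\Lambda_\gamma$ the union of its supports. Its coefficient $c_\gamma$ is the product of its tag coefficients, times $\xi^{|\Lambda_\gamma|}\sigma^{|\bigcup Y|}$. The expression above is therefore of the form treated in Theorem 3.2.

We discard all insertions with two or more large tags. This does not change the terms of order zero and one in $\eta$.

**Step 3** (checking the margin). Let $|\xi|\le1+\kappa/2$, so that $|w|\le1-\kappa/2$. Give a small tag $\mathfrak t$ with support $\Lambda_{\mathfrak t}$ the weight $\omega(\mathfrak t)=2^{|\Lambda_{\mathfrak t}|}|\beta_g(Y)|$. By (4.3) and translation invariance, for every gate $v$,
$$\sum_{\mathfrak t:\,v\in\Lambda_{\mathfrak t}}\omega(\mathfrak t)\,\mathrm e^{|\Lambda_{\mathfrak t}|}\le\kappa_n\sum_{u=1}^nC_1^u\le1.$$

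For finite $\Lambda\subset\Gamma$, let $Z_j(\Lambda)$ be the total weight of the collections of small tags in which each tag is linked to $\Lambda$ by an overlapping chain of at most $j$ tags. Then $Z_0=1$, and by induction
$$Z_{j+1}(\Lambda)\le\prod_{\mathfrak t:\,\Lambda_{\mathfrak t}\cap\Lambda\ne\emptyset}\big(1+\omega(\mathfrak t)Z_j(\Lambda_{\mathfrak t})\big)\le\mathrm e^{|\Lambda|}.\tag{4.4}$$

In each insertion distinguish one tag, taking the large tag if there is one, and translate its root to the origin. Bound $\sigma^{|\bigcup Y|}$ by the factor $\sigma^{|Y|}$ of that tag alone. Sum over the remaining tags using (4.4). With (4.3), this gives
$$\sum_{\gamma\in\mathcal I/\Gamma}|c_\gamma|\le\kappa\sum_{u\ge1}(C_1\sigma)^u+|\eta|R\kappa\sum_{u\ge n\vee1}(C_1\sigma)^u\le\frac\kappa8+2|\eta|R\kappa\,(C_1\sigma)^{n\vee1}.$$
Hence (3.4) holds whenever
$$|\eta|\le\big(16R\,(C_1\sigma)^{n\vee1}\big)^{-1}.$$

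**Step 4** (conclusion). Take $\xi=1$. The coefficient of $\eta$ is the $\tau$-derivative of the interpolation between $M_n$ and $M_{n+1}$. Theorem 3.2 and Cauchy's estimate bound it, and integration in $\tau$ yields
$$\sup_{|z|<1}\|M_{n+1}(z)-M_n(z)\|\le16R\,(C_1\sigma)^{n\vee1}.$$
The sum over $n\ge0$ is at most $C\varepsilon$. By Step 1, $M_n\to F$ uniformly on the disc, and $\|K(z)\|\le C\varepsilon$.

Finally take $\tau=\eta=0$. By Theorem 3.2, the coefficient of $z^t$ has norm at most one for $|\xi|\le1+\kappa_n/2$. If $t\ge2$, every layer of a contributing history contains an active gate, because $Q\Pi=\Pi Q=0$. That coefficient therefore vanishes to order $t$ at $\xi=0$. By the Schwarz lemma, its norm at $\xi=1$ is at most $(1+\kappa_n/2)^{-t}$.

So $M_n$ is a uniform limit of its Taylor polynomials. Their coefficients are local, since they involve finitely many layers. $\square$

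## 5. Normal diffusion

**Theorem 5.1.** *Let $d\ge2$. There is $\varepsilon_0=\varepsilon_0(d)>0$ with the following property. If $U$ is $\varepsilon$-scrambling with $0<\varepsilon\le\varepsilon_0$, then for every $\rho\in(0,1)$ there is a real symmetric matrix $D=D(\rho,U)$ for which (1.2) and (1.3) hold. It satisfies*
$$\big\|D-\tfrac12I\big\|\le C\varepsilon\le\tfrac14.$$

### 5.1. The elliptic problem

Let $\mathcal K$ be the fiber of the classical subspace. Its elements are pairs of periodic functions on the finite nonempty sets $a\subset\mathbb Z^d$, where $a$ labels $\prod_{x\in a}\hat n_x$.

On classical observables, $P_b$ averages over the permutations of $b$. So the matrix of $\Pi$ is nonnegative and doubly stochastic, and it moves barycenters by at most one in each coordinate. By Schur's test, $k\mapsto\Pi(k)$ is smooth in operator norm.

Define a gradient $\nabla_k:\mathcal K\to\mathcal K^2$ by
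$$\nabla_ku=\big((1-J)u,\ (1-\Pi(k))u\big).$$
In operator norm,
$$\nabla_{\delta p}=\nabla_0+\delta B_p+O(\delta^2),\tag{5.1}$$
with $B_p$ linear in $p$ and $\|B_p\|\le C|p|$.

**Lemma 5.2.** *The kernel of $\nabla_0$ is $\mathbb Ce$.*

*Proof.* If $\nabla_0u=0$, the two components of $u$ are equal. They are invariant under permutations of any block of either layer. Hence $u(a)$ depends only on $|a|$. For each cardinality at least two there are infinitely many translation classes, so square summability forces $u(a)=0$ there. $\square$

Define an operator $\mathsf A(z,k)$ on $\mathcal K^2$ by
$$\big\langle(v_1,v_2),\mathsf A(u_1,u_2)\big\rangle=\frac z2\langle v_1,u_1\rangle+\big\langle v_2-(1-\Pi)v_1,\ (z-JK)u_2\big\rangle,$$
where $\Pi=\Pi(k)$ and $K=K(z,k)$.

**Lemma 5.3.** *For $\varepsilon_0$ small and $z\in[\frac9{10},1]$,*
$$1-F(z,k)=(1-z)+\nabla_k^*\,\mathsf A(z,k)\,\nabla_k,\qquad\operatorname{Re}\mathsf A(z,k)\ge\tfrac1{10},\qquad\|\mathsf A(z,k)\|\le C.\tag{5.2}$$
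*Both $\mathsf A$ and $\mathsf A^*$ are strongly continuous in $(z,k)$.*

*Proof.* We have
$$1-F=(1-z)+z(1-J)+J\big(z(1-\Pi)-JK\big).$$
The identity in (5.2) follows from (3.3), together with
$$1-J=\tfrac12(1-J)^2,\qquad(1-\Pi)J=(1-\Pi)-(1-\Pi)(1-J).$$

Write $r_i=\|u_i\|$. The real part of the quadratic form is at least
$$z\big(\tfrac12r_1^2+r_2^2-r_1r_2\big)-\|K\|(r_1+r_2)r_2\ge\big(\tfrac z6-2\|K\|\big)(r_1^2+r_2^2).$$
By Theorem 3.3 we may assume $\|K\|\le1/40$. Continuity follows from Remark 3.4. $\square$

Let $\mathcal R$ be the closure of the range of $\nabla_0$, and write $\mathsf A=\mathsf A(1,0)$. By the Lax–Milgram theorem, there is a unique $G_p$ with
$$G_p\in B_pe+\mathcal R,\qquad\mathsf AG_p\perp\mathcal R.\tag{5.3}$$
Put $\mathfrak D(p)=\langle B_pe,\mathsf AG_p\rangle$. This is a quadratic form in $p$, so far with complex coefficients.

By (2.2) and (3.2), for $|z|<1$,
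$$\sum_{t\ge0}z^t\widehat S(k,t)=\big\langle e,(1-F(z,k))^{-1}e\big\rangle.\tag{5.4}$$

### 5.2. Proof of Theorem 5.1

**Step 1** (the Green–Kubo limit). Fix $z\in[\frac9{10},1)$ and let $k=\delta p$. Write
$$(1-z)(1-F(z,k))^{-1}e=e+\delta\psi^\delta.$$
By (5.2),
$$(1-z)\psi^\delta+\nabla_k^*\,\mathsf A(z,k)\big(\delta^{-1}\nabla_ke+\nabla_k\psi^\delta\big)=0.\tag{5.5}$$
The operators $1-F(z,k)$ are strongly continuous in $k$ and have uniformly bounded inverses. So, as $\delta\to0$, $\psi^\delta$ converges in norm to the solution $\psi_z$ of
$$(1-z)\psi_z+\nabla_0^*\,\mathsf A(z,0)G^z=0,\qquad G^z=B_pe+\nabla_0\psi_z.\tag{5.6}$$

Pair (5.5) with $e$ and use (5.4). This gives
$$(1-z)^2\sum_tz^t\big(\widehat S(\delta p,t)-1\big)=-\delta^2\big\langle B_pe,\mathsf A(z,0)G^z\big\rangle+o(\delta^2).$$
The function $S(\cdot,t)$ is bounded by one and supported in $B(0,t)$. We may therefore expand the left side in $\delta$ term by term, and obtain
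$$\frac{(1-z)^2}2\sum_tz^t\sum_y(p\cdot y)^2S(y,t)=\big\langle B_pe,\mathsf A(z,0)G^z\big\rangle.$$

Pairing (5.6) with $\psi_z$ shows that $G^z$ and $(1-z)\|\psi_z\|^2$ stay bounded as $z\uparrow1$. In particular $(1-z)\psi_z\to0$. Every weak limit point of $G^z$ thus satisfies (5.3), so $G^z\rightharpoonup G_p$. The right side converges to $\mathfrak D(p)$.

The function $S$ is real, because $\hat n_y$ commutes with the density matrix of $\langle\cdot\rangle_\rho$. Hence $\mathfrak D(p)=p\cdot Dp$ for a real symmetric matrix $D$, and (1.2) holds.

**Step 2** (the value of $D$). Step 1 also applies with $\mathbb U$ replaced by $J\Pi$, in which case $K=0$. Denote the corresponding objects by $\mathsf A^0$, $G_p^0$ and $\mathfrak D^0$.

In that dynamics, each layer replaces $\hat n_x$ by its average over the block. The center of the block then makes independent steps $\pm1$ in each coordinate. The mean square displacement in direction $p$ is $|p|^2t+O(1)$, so $\mathfrak D^0(p)=\frac12|p|^2$.

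We have $\|\mathsf A-\mathsf A^0\|\le C\varepsilon$ and $\|G_p^0\|\le C|p|$. Since $G_p-G_p^0\in\mathcal R$, (5.3) gives
$$\tfrac1{10}\|G_p-G_p^0\|^2\le\big|\big\langle G_p-G_p^0,(\mathsf A-\mathsf A^0)G_p^0\big\rangle\big|.$$
Hence $\|G_p-G_p^0\|\le C\varepsilon|p|$, and $|\mathfrak D(p)-\frac12|p|^2|\le C\varepsilon|p|^2$.

**Step 3** (diffusive scaling). Fix $\lambda>0$ and $p\ne0$. Put $k=\delta p$ and $z=1-\lambda\delta^2$, and set
$$u_\delta=\delta^2(1-F(z,k))^{-1}e,\qquad G_\delta=\delta^{-1}\nabla_ku_\delta.$$
For every $v\in\mathcal K$,
$$\lambda\langle v,u_\delta\rangle+\big\langle\delta^{-1}\nabla_kv,\ \mathsf A(z,k)G_\delta\big\rangle=\langle v,e\rangle.\tag{5.7}$$

Taking $v=u_\delta$ shows that $u_\delta$ and $G_\delta$ are bounded. Along a subsequence, $u_\delta\rightharpoonup u$ and $G_\delta\rightharpoonup G$. Since $\nabla_ku_\delta\to0$, Lemma 5.2 gives $u=se$ for some $s\in\mathbb C$.

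By (5.1),
$$G_\delta=\delta^{-1}\nabla_0u_\delta+B_pu_\delta+O(\delta).$$
The subspace $\mathcal R$ is weakly closed, so $G\in sB_pe+\mathcal R$. Taking $v=\delta v'$ in (5.7), with $v'$ fixed, shows that $\mathsf AG\perp\mathcal R$. Thus $G=sG_p$.

Taking $v=e$ now gives $s(\lambda+\mathfrak D(p))=1$. The limit does not depend on the subsequence, so by (5.4),
$$\delta^2\sum_t(1-\lambda\delta^2)^t\,\widehat S(\delta p,t)\longrightarrow\frac1{\lambda+p\cdot Dp}.\tag{5.8}$$

**Step 4** (removing the Laplace transform). The operator $\mathbb U(k)$ is unitary. By (2.2), there is a probability measure $\nu_\delta$ on $[-\pi\delta^{-2},\pi\delta^{-2}]$ with
$$\widehat S(\delta p,t)=\int e^{i\delta^2t\omega}\,\nu_\delta(d\omega).$$
The left side of (5.8) is the integral of
$$\frac{\delta^2}{1-(1-\lambda\delta^2)e^{i\delta^2\omega}}$$
against $\nu_\delta$. This function differs from $(\lambda-i\omega)^{-1}$ by $o(1)$ uniformly on that interval: the convergence is uniform on compact sets, and both functions are $O(1/|\omega|)$.

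Every vague limit point $\nu$ of $\nu_\delta$ therefore satisfies
$$\int\frac{\nu(d\omega)}{\lambda-i\omega}=\frac1{\lambda+p\cdot Dp}\qquad\text{for all }\lambda>0.$$
This identifies $\nu$ as the Cauchy law of scale $p\cdot Dp$, which has mass one. So $\nu_\delta\to\nu$ weakly, and the characteristic functions converge locally uniformly. This is (1.3) for $p\ne0$. For $p=0$, charge conservation gives $\widehat S(0,t)=1$. $\square$

## 6. Typical gates

The charge-conserving gates form the compact group
$$\mathcal G=\prod_{j=0}^mU(V_j),$$
where $V_j$ is the eigenspace $N_b=j$. Each $V_j$ has dimension at least $q^m$.

**Theorem 6.1.** *For $q\ge2$, a Haar-distributed $U\in\mathcal G$ is $\big(Cq^{-1}\sqrt{\log q}\big)$-scrambling with probability at least $1-C\mathrm e^{-q}$.*

*Consequently, for $d\ge2$ and $q$ large, there is an open subset of $\mathcal G$, of Haar measure at least $1-C\mathrm e^{-q}$, on which (1.2) and (1.3) hold at every density with $D\ge\frac14I$.*

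We use the following concentration inequality [MM13]. Give a product of unitary groups of sizes at least $N$ its Haar measure and the $\ell^2$-sum of the Hilbert–Schmidt metrics. Then every $\ell$-Lipschitz function $f$ satisfies
$$\mathbf P(f\ge\mathbf Ef+s)\le\exp(-cNs^2/\ell^2),\tag{6.1}$$
with $c$ an absolute constant.

*Proof.* We may take $\rho=\frac12$, so that the norm $\|\cdot\|_2$ is the normalized Hilbert–Schmidt norm. Fix $x\in b$ and a spectral projection $\pi$ of $n_x$. Put $n=(2q)^{m-1}$. For an $n\times n$ matrix $X$ acting on the other sites, set
$$\Phi_U(X)=E_x\,\mathcal U_b(1-P_b)(\pi\otimes X).$$
It suffices to bound the norm of $\Phi_U$ for each of the $2m$ choices of $(x,\pi)$.

**Step 1** (a fixed matrix). Under $\mathcal G$, the range of $1-P_b$ splits into inequivalent irreducible representations. They are the spaces $\operatorname{Hom}(V_j,V_{j'})$ for $j\ne j'$, and the traceless operators on each $V_j$. Each has dimension at least $q^{2m}-1$.

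By Schur's lemma, the covariance operator of $\mathcal U_b(1-P_b)(\pi\otimes X)$ has norm at most $\|X\|_2^2/(q^{2m}-1)$. The projection $E_x$ has rank $2n^2$ on the block. Hence
$$\mathbf E\|\Phi_U(X)\|_2\le C\|X\|_2/q.$$

Suppose $X$ has rank at most $r$ and operator norm at most one, so that $\|X\|_2\le\sqrt{r/n}$. The function $U\mapsto\|\Phi_U(X)\|_2$ is $2q^{-m/2}$-Lipschitz. By (6.1), for $s\ge1$,
$$\mathbf P\Big(\|\Phi_U(X)\|_2\ge(C+s)\,q^{-1}\sqrt{r/n}\Big)\le\mathrm e^{-cs^2nr}.$$

**Step 2** (all matrices of a given rank). Such matrices are products of an $n\times r$ contraction and an $r\times n$ contraction. They therefore admit a $\frac14$-net in operator norm with at most $\mathrm e^{Cnr}$ elements. The difference between a matrix and a nearby net point is a sum of two matrices of rank at most $r$ and norm at most $\frac14$. So the supremum of $\|\Phi_U(X)\|_2$ over the class is at most twice its maximum over the net.

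Take $s$ to be a large constant and sum over $r$. With probability at least $1-2\mathrm e^{-n}$,
$$\|\Phi_U(X)\|_2\le Cq^{-1}\sqrt{\operatorname{rank}(X)/n}\;\|X\|_{\rm op}\qquad\text{for all }X.$$

**Step 3** (general matrices). Let $s_1\ge s_2\ge\cdots$ be the singular values of $X$. Split its singular value decomposition into the index ranges $[2^l,2^{l+1})$. We have $\sum_l2^ls_{2^l}^2\le2n\|X\|_2^2$. By Step 2 and the Cauchy–Schwarz inequality,
$$\|\Phi_U(X)\|_2\le Cq^{-1}\sum_ls_{2^l}\sqrt{2^l/n}\le Cq^{-1}\sqrt{\log n}\;\|X\|_2.$$
This proves the first assertion.

The norms in Assumption 3.1 are continuous in $U$. The set of gates for which they are all less than $\varepsilon_0$ is therefore open, and Theorem 5.1 applies to it. $\square$
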